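\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\crys}{\mathrm{crys}}
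\newcommand{\red}{\mathrm{red}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}
\title{A closing lemma for isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the action of Frobenius on the moduli of isocrystals of a smooth projective variety over a finite field, liftable or not. On a closed analytic subspace stable under Frobenius, every invariant probability measure is supported on the Zariski closure of the $F$-isocrystals it contains. Over $\ol\F_p$ we deduce a relative form of de Jong's conjecture, and the hard Lefschetz theorem for a class of isocrystals without Frobenius structure which includes all semisimple infinitesimal ones.
\end{abstract}

\tableofcontents

\section*{Introduction}
Over the complex numbers, the finite \'etale coverings of a smooth projective variety govern its integrable connections. This is the theorem of Mal\v{c}ev and Grothendieck, and it rests on the finite generation of the topological fundamental group. It concerns morphisms as much as varieties: if $f:Y\to X$ is trivial on \'etale fundamental groups, every connection on $X$ becomes constant on $Y$.

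\medskip

In characteristic $p>0$ there is no such finitely generated group. For stratified bundles the expected statements hold nevertheless. The simply connected case is due to Esnault and Mehta \cite{EM}, the abelian case to Esnault and Sun \cite{ESu}, and the relative case to Esnault and Srinivas \cite{ESr} (see also \cite{Sun}). Their common tool is Hrushovski's theorem, which supplies periodic points of Frobenius on moduli spaces of bundles.

\medskip

For isocrystals, the simply connected case was conjectured by de Jong. Esnault and Shiho \cite{ES} prove it for convergent isocrystals whose Frobenius divisions have strongly semistable lattices, in particular in rank $1$ and when $\mu_{\max}(\Omega^1_X)\le0$. Isocrystals with a Frobenius structure over a finite field have $\ell$-adic companions, which settle the question for them \cite{Abe, AE, Ked}. So the general problem is to pass from an arbitrary convergent isocrystal to those which are periodic under Frobenius. Their moduli are $p$-adic analytic, Frobenius contracts some directions, and Hrushovski's theorem does not apply. We provide a substitute for it. Its first consequence is the following.

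\begin{thm}\label{intro1}
Let $f:Y\to X$ be a morphism of connected smooth projective varieties over $\ol\F_p$, and let $\Gamma$ be the image of the induced map of \'etale fundamental groups. Then
\begin{itemize}
\itemsep0em
\item[(1)] $\Gamma$ is trivial if and only if $f^*\cE$ is unipotent for every convergent isocrystal $\cE$ on $X$;
\item[(2)] if $\Gamma$ is abelian, the absolutely irreducible constituents of $f^*\cE$ have rank $1$ for every such $\cE$.
\end{itemize}
\end{thm}

Here unipotent means an iterated extension of constant objects. Nothing is assumed about $p$, the rank, lattices, $\Omega^1_X$ or liftability. For $f=\mathrm{id}$, part (1) gives de Jong's conjecture for convergent isocrystals over $\ol\F_p$, since a simply connected variety has $H^1_{\crys}=0$.

\medskip

The second consequence is a crystalline counterpart of Simpson's hard Lefschetz theorem for semisimple complex local systems.

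\begin{thm}\label{intro2}
On a connected smooth projective variety $X$ over $\ol\F_p$, the hard Lefschetz theorem holds for every semisimple infinitesimal isocrystal and for every convergent isocrystal of rank $1$. If $\mu_{\max}(\Omega^1_X)\le 0$, it holds for every semisimple convergent isocrystal.
\end{thm}

The idea of deducing such statements from the density of arithmetic objects is Drinfeld's \cite{Dri}. Esnault and Kerz \cite{EK1,EK2} made it into a conjecture for $\ell$-adic local systems in characteristic $p$, and proved it in rank $1$. On the crystalline side, following a proposal of Deligne \cite{Del}, Abe and Yu \cite{AY} realize Frobenius pullback on a liftable variety as an endomorphism $V$ of an open subspace of the analytic moduli space of connections. They prove a Lefschetz formula for it, and ask what can be done without a lifting. We use their construction for curves only. The isocrystals on an arbitrary $X$ are studied through their restrictions to finitely many curves, which we show to form a closed analytic subspace (Theorem~\ref{thm:moduli}). The main result, made precise in Theorem~\ref{thm:closing}, is then:

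\begin{thm}\label{intro3}
Let $Z$ be a closed analytic subspace of the moduli space which is stable under $V$. Every $V$-invariant probability measure on the Berkovich space $Z$ is supported on the Zariski closure of the periodic points of $Z$.
\end{thm}

Let us sketch the proof. The determinant of cohomology gives a line bundle $L$ with $V^*L$ close to $L^q$. Thus $V$ resembles a polarized endomorphism of a projective variety, for which the density of periodic points is a theorem of Fakhruddin \cite{Fak}. His proof specializes to a place of good reduction, which an analytic map need not have. We use instead the compact operators $\sigma\cdot V^{n*}$ on the coherent cohomology of $L^{-m}$, where $\sigma$ is a section of $V^{n*}L^m\otimes L^{-m}$. The Woods Hole formula suggests that the alternating sum of their traces is zero when $\sigma$ vanishes at the fixed points. We show that the trace is zero in each degree separately (Proposition~\ref{prop:trace}). A $p$-adic analogue of the Berger--Wang theorem \cite{BW} then makes long products of these operators very small. Finally, Koszul complexes turn this estimate on cohomology into an estimate along every orbit (Proposition~\ref{prop:ineq}).

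\medskip

The method has limits. The ground field has to be $\ol\F_p$. In Theorem~\ref{intro1}~(1) we obtain unipotence, where one expects constancy. We also do not prove hard Lefschetz for all semisimple convergent isocrystals; see Remark~\ref{rem:limits}.

\section{Preliminaries}\label{sec:prel}

This section collects what we need on isocrystals with coefficients, on companions, and on moduli of connections on curves.

\medskip

Varieties are smooth, projective and geometrically connected over $\F_q$, which we enlarge whenever convenient. We write $F$ for the $q$-power Frobenius and $\pi_1$ for the geometric \'etale fundamental group. Put $k=\ol\F_q$, $W=W(\F_q)$, $K=W[1/p]$ and $\breve K=W(k)[1/p]$. A {\it coefficient field} $K'$ is a finite extension of $K$ or of $\breve K$. It has ring of integers $W'$ and uniformizer $\varpi$. Analytic spaces are strictly analytic Berkovich spaces over $K$, and a point is {\it classical} if it is defined over a finite extension of $K$. Periodic points are $\ol K$-points fixed by an iterate.

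\medskip

Let $R$ be a $W$-algebra in which $p$ is nilpotent. An {\it $R$-crystal} on a variety $X$ is a crystal of finitely presented $\cO_{X/W}\otimes_WR$-modules. On a smooth local lift of $X$ it is a module with an $R$-linear quasi-nilpotent integrable connection, and it is called {\it flat} if these modules are $R$-flat. For flat $R$-crystals $E',E$, the complex
\begin{equation}\label{eq:perfect}
R\Gamma_{\crys}(X,R\mathcal Hom(E',E))
\end{equation}
is perfect over $R$ and commutes with base change. Indeed, modulo $p$ it is filtered by the complexes $R\Hom(E',E\otimes\Omega^j_X)$.

\medskip

Passing to the limit gives $W'$-crystals, and inverting $p$ gives isocrystals with coefficients in $K'$. For $K'=\breve K$ these are the isocrystals on $X_k$. A {\it lattice} of an isocrystal is a $\varpi$-torsion free crystal $E$ representing it, and we put $\ol E=E/\varpi E$. The class of $\ol E$ in the Grothendieck group of coherent sheaves does not depend on the lattice \cite[proof of Prop.~3.1]{ES}.

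\medskip

By Frobenius descent \cite[\S4]{BerII}, the $K'$-linear functor $F^*$ on isocrystals is fully faithful, has essential image stable under subobjects, and induces isomorphisms on cohomology. It is an equivalence on convergent isocrystals \cite[Cor.~4.10]{Ogu}. For convergent $\cE$ and $n\in\Z$ we define $\cE^{(n)}$ by $(F^*)^n\cE^{(n)}=\cE$. For $n\ge0$ these are twists, by automorphisms of $k/\F_q$, of the divisions by absolute Frobenius used in \cite{ES}. An isocrystal $\cA$ with coefficients finite over $K$ is {\it periodic} if $F^{n*}\cA\cong\cA$ for some $n\ge1$.

\medskip

Fix a very ample $\cO_X(1)$. A connection is called semistable if it is torsion free and Gieseker semistable as a connection.

\begin{lem}\label{lem:langton}
An irreducible isocrystal has a lattice with semistable reduction.
\end{lem}

\begin{proof}
For slope semistability this is \cite[Prop.~4.1]{ES}, whose proof is unchanged when $p$ is replaced by $\varpi$. One continues Langton's algorithm, one coefficient of the Hilbert polynomial at a time, as in \cite[Thm.~2.B.1]{HL} and \cite[\S5]{Lan14}. It replaces $E^n$ by the kernel $E^{n+1}$ of $E^n\to\ol{E^n}/B^n$, with $B^n$ the maximal destabilizing subconnection. The argument given there takes place on the special fibre. It shows that if the algorithm does not stop, then after renumbering $E^0/E^n$ is flat over $W'/\varpi^n$ with reduction $\ol{E^0}/B^0$. The limit is a non-zero quotient of smaller rank, which is impossible.
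\end{proof}

For an isocrystal $\cE$ of rank $r$ with lattice $E$, put
$$D_\cE(n,m)=\chi\big((F^{n*}\ol E)(m)\big)-r\chi(\cO_X(m)).$$
We call $\cE$ {\it numerically trivial} if $D_\cE=0$ for all $n\ge0$ and all $m$. This property is preserved by $F^*$. Convergent isocrystals have it, by \cite[Prop.~3.1]{ES}.

\begin{lem}\label{lem:num}
Subquotients of a numerically trivial isocrystal are numerically trivial.
\end{lem}

\begin{proof}
By Riemann--Roch, $D_\cE$ is a polynomial in $q^n$ and $m$ which is divisible by the variable $q^n$. It is additive in $\cE$. So it suffices to show, for any $\cE$ with $D_\cE\ne0$, that the leading coefficient in $m$ is negative for $n\gg0$. For this it is enough to bound that coefficient from above. Restricting to a general complete intersection, we may assume that $D_\cE$ is independent of $m$.

On a curve every lattice has degree $0$, because its generic fibre carries a connection in characteristic $0$. Hence Lemma~\ref{lem:langton} represents the class of $F^{n*}\ol E$ by a slope semistable connection of degree $0$. The maximal slope of the underlying sheaf is bounded independently of $n$ \cite[I, Lem.~3.3]{Sim}. Only the constant term of its Hilbert polynomial varies. By \cite[Thm.~4.4]{Lan04}, those of these sheaves for which $D_\cE\ge0$ form a bounded family. So $D_\cE$ is bounded above.
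\end{proof}

We say that $\cE$ satisfies {\it hard Lefschetz} if, for $d=\dim X$, $\eta=c_1(\cO_X(1))$ and all $i\ge0$, the map $\eta^i:H^{d-i}_{\crys}(X,\cE)\to H^{d+i}_{\crys}(X,\cE)$ is bijective.

\begin{lem}\label{lem:comp}
Let $\cA$ be an absolutely irreducible periodic isocrystal on $X$, and let $g:Y\to X$ be a morphism of varieties.
\begin{itemize}
\itemsep0em
\item[(1)] If $\pi_1(g)$ has trivial (resp.\ abelian) image, the absolutely irreducible constituents of $g^*\cA$ are constant (resp.\ of rank $1$).
\item[(2)] If $\pi_1(g)$ is surjective, $g^*\cA$ is absolutely irreducible, and is constant only if $\cA$ is.
\item[(3)] $\cA$ satisfies hard Lefschetz.
\end{itemize}
\end{lem}

\begin{proof}
After enlarging $\F_q$, the isocrystal $\cA$ underlies an irreducible $\ol\Q_p$-$F$-isocrystal. Fix an isomorphism $\ol\Q_p\cong\ol\Q_\ell$ with $\ell\ne p$. Every irreducible $F$-isocrystal on a variety has a companion, that is, an irreducible lisse Weil sheaf with the same characteristic polynomials of Frobenius, and it is pure up to a twist \cite{AE,Ked}. On both sides these polynomials determine the semisimplification \cite[Appendix]{Abe}. Over a large finite field, the constituents of an $F$-isocrystal are irreducible as isocrystals, and those of a Weil sheaf are geometrically irreducible. Therefore $g^*\cA$ and the pullback of the companion of $\cA$ have geometric constituents of the same ranks, and equally many constant ones. For the companion, (1) and (2) are clear. Assertion (3) is the hard Lefschetz theorem for pure $F$-isocrystals \cite{Car}.
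\end{proof}

We turn to curves. Let $C$ be a curve of genus $g\ge2$, with a lift $C_W$ and a section $c$. Let $\bM$ be the moduli scheme over $W$ of semistable connections of rank $r$ and degree $0$ on $C_W$ \cite[Thm.~1.1]{Lan14}. It is quasi-projective, it is a good quotient of a parameter scheme $Q$, and $\bM_K$ is normal \cite[II, Thm.~11.1]{Sim}. By construction, a power of $\det R\Gamma(E((g-1)c))^{-1}$ descends to an ample line bundle on $\bM$. We multiply it by its pullback under $E\mapsto E^\vee$. This gives an ample line bundle $L$ on $\bM$ which descends a power of
$$\Theta(E)=\big(\det R\Gamma(E)\otimes\det R\Gamma(E^\vee)\big)^{-1}.$$
For a family $E$ of bundles on $C$ over a base of characteristic $p$, we have
\begin{equation}\label{eq:theta}
\Theta(F^*E)\cong\Theta(E)^{q}.
\end{equation}
Indeed $R\Gamma(F^*E)=R\Gamma(E\otimes F_*\cO_C)$, the bundle $F_*\cO_C$ is filtered by $q$ line bundles $\cO_C(D)$, and twisting by $D$ changes $\det R\Gamma(E)$ and $\det R\Gamma(E^\vee)$ by inverse factors.

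\medskip

Let $\Nil\subset\bM\otimes\F_q$ be the locus where the $p$-curvature is nilpotent. It is projective, and the same holds for the moduli of semistable connections on any variety over $\F_q$. To see this, note that the ring of PD-differential operators acts on a nilpotent connection of rank $r$ through a fixed $\cO$-coherent quotient. So such a connection over the fraction field of a discrete valuation ring extends over the ring, and Langton's theorem \cite[\S5]{Lan14} applies. Let $M=\,]\Nil[\,\subset\bM_K^{\rm an}$ be the tube of $\Nil$. Valuations lift along the good quotient $Q\to\bM$ after a finite extension, so every classical point of $M$ is represented by an isocrystal on $C$.

\begin{thm}[Abe--Yu {\cite[Thms.~6.2.1, 6.4.4, \S7.3]{AY}}]\label{thm:AY}
There is a morphism $V:M\to M$ which induces $F^*$ on classical points. At a fixed point of $V^n$, the number $1$ is not an eigenvalue of $V^n$ on the tangent space.
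\end{thm}

In particular the fixed locus of $V^n$ is discrete and reduced.

\medskip

Let $h_1,\dots,h_e$ be linear coordinates on the space of characteristic polynomials of $p$-curvatures on $C$. A locally free lattice $E$ on $C$ gives elements $h_j(E/pE)\in W'/p$.

\begin{lem}\label{lem:hitchin}
These elements depend only on the semisimplification of the isocrystal.
\end{lem}

\begin{proof}
We work in the local ring at the generic point of the special fibre, which is a discrete valuation ring with uniformizer $\varpi$. Let $t$ be a coordinate. For a basis $(e_i)$ of $E$, let $A$ be the matrix of the vectors $\nabla(d/dt)^pe_i$. Modulo $p$ it is the matrix of the $p$-curvature. Given a second lattice, we can choose $(e_i)$ so that it has a basis $(\varpi^{n_i}e_i)$. This conjugates $A$ by a constant diagonal matrix. In a basis adapted to a subobject, $A$ is block triangular.
\end{proof}

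The $h_j$ are invariant functions on $Q\otimes\F_q$. By geometric reductivity \cite{Ses}, some $p$-powers $H_j$ of them descend to $\bM\otimes\F_q$, where they have zero set $\Nil$. By Lemmas~\ref{lem:langton} and \ref{lem:hitchin}, every isocrystal of rank $r$ on $C$ defines a point of $M$. Put
$$U=\{|H_j|^p\le|p|\ \text{ for all } j\}\subset M,$$
using local lifts of the $H_j$. A Frobenius pullback has zero $p$-curvature modulo $p$, so $|H_j|\le|p|$ on $V(M)$. Hence
\begin{equation}\label{eq:inner}
V(M)\subset\mathrm{Int}(U).
\end{equation}
A flat formal model $\fU$ of $U$ is obtained by adjoining the $H_j^p/p$ to $\cO_\bM$ and completing. Modulo $p$ these functions do not depend on the lifts. They embed $\fU\otimes\F_q$ as a closed subscheme of the product of $\mathbb A^e$ with a thickening of $\Nil$. So $\fU\otimes\F_q$ is projective over $\mathbb A^e$, and $L$ is ample on it.

\medskip

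For a finite family of curves, the symbols $M,V,U,\fU,L,\Nil$ denote the products of these objects.

\section{Statement of the main results}\label{sec:results}

Let $X$ be a variety, and let $(C_i\to X)$ be a finite family of curves of genus $\ge2$ mapping to $X$. By restriction, an isocrystal $\cE$ of rank $r$ on $X$ with coefficients in $K'$ defines a point $[\cE]\in M(K')$.

\begin{thm}\label{thm:moduli}
Given $X$ and $r$, the following holds for every sufficiently large finite family of curves. The points $[\cE]$, with $\cE$ numerically trivial of rank $r$, lie in a $V$-stable closed analytic subspace $M_X\subset M$, and $V[\cE]=[F^*\cE]$. Each $\ol K$-point of $M_X$ comes from a finite non-empty set of such semisimple isocrystals. It is periodic if and only if they are.
\end{thm}

This is proved in Section~\ref{sec:moduli}. For a closed analytic subspace $Z\subset U$ with $V(Z)\subset Z$, let $Z^{\per}$ be the Zariski closure of the set of periodic points of $Z$. Section~\ref{sec:closing} is devoted to the next theorem.

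\begin{thm}\label{thm:closing}
Every $V$-invariant Radon probability measure on $Z$ is supported on $Z^{\per}$. In particular, every non-empty compact subset of $Z$ which is mapped into itself by $V$ meets $Z^{\per}$.
\end{thm}

We call a convergent isocrystal $\cE$ on $X_k$ {\it asymptotically semistable} if the following holds for every smooth projective curve mapping to $X_k$ and every $a\ge0$. For $n\gg0$, the pullback to the curve of the $n$-th division of $\cE$ by absolute Frobenius has a lattice whose reduction is a vector bundle with semistable $a$-th Frobenius pullback.

\begin{thm}\label{thm:HL}
Let $\cE$ be an asymptotically semistable convergent isocrystal on $X_k$.
\begin{itemize}
\itemsep0em
\item[(1)] The periodic points are Zariski dense in the Zariski closure in $U$ of $\{[\cE^{(n)}]\}_{n\in\Z}$.
\item[(2)] If $\cE$ is semisimple, it satisfies hard Lefschetz.
\end{itemize}
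\end{thm}

This theorem and Theorems~\ref{intro1}, \ref{intro2} are proved in Section~\ref{sec:appl}.

\begin{rem}\label{rem:limits}
One cannot expect $Z=Z^{\per}$ for all $Z$. Let $\omega$ be a generator of the $1$-forms on the canonical lift of an ordinary elliptic curve. The isocrystals $(\cO,d+t\omega)$, $|t|<1$, form a disc which Frobenius contracts to its centre. It is natural to ask whether $Z=Z^{\per}$ as soon as the convergent points are Zariski dense in $Z$. A positive answer would remove the hypothesis of asymptotic semistability from Theorem~\ref{thm:HL}. We are unable to exclude a convergent orbit which approaches $Z^{\per}$ in both directions of time without lying in it.
\end{rem}

\section{Proof of Theorem \ref{thm:moduli}}\label{sec:moduli}

We construct a parameter space for isocrystals on $X$ which is proper over $M$. Automorphisms are removed by a framing, as is customary for sheaves and for quiver representations.

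\medskip

Consider the semistable connections on $X$ with Hilbert polynomial $r\chi(\cO_X(m))$. By a {\it subobject} of such a connection we mean a non-zero subconnection with the same reduced Hilbert polynomial. The pairs $E'\subset E$ of a connection and a subobject form a bounded family. For $x\in X(k)$, it is an open condition on the pair that $E$ and $E/E'$ be locally free at $x$. So there is a finite set $\Sigma$ of points, which we may assume rational, such that every pair satisfies this condition at some point of $\Sigma$.

A {\it framing} of a connection or a crystal $E$ over $R$ is a family of linear maps $\alpha_x:E_x\to R^r$ for $x\in\Sigma$, where $E_x$ is the fibre at $x$. It is {\it stable} if no subobject of a geometric fibre of $E$ is killed by all the $\alpha_x$.

\begin{lem}\label{lem:N0}
Semistable connections with a stable framing have no non-trivial automorphisms, and have a fine moduli scheme $\fN_0$ over $\F_q$. The locus in $\fN_0$ where the $p$-curvature is nilpotent is projective.
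\end{lem}

\begin{proof}
Over a field, the image of a non-zero endomorphism is a subobject, so an endomorphism killed by the framing is zero. The case of a general base follows by flatness and d\'evissage.

The coarse moduli scheme $M_0$ of unframed connections is a good quotient by $G=GL_P$ of the scheme $Q_0$ of connections with a basis of $H^0(E(m_0))$, for $m_0\gg0$ \cite{Sim,Lan14}. The scheme $Q_1$ of framings is affine over $Q_0$, hence over $M_0$. We apply King's numerical criterion \cite{Kin} to $Q_1$, locally over $M_0$.

A one-parameter subgroup which has a limit in $Q_0$ amounts to a decreasing filtration $\mathrm{Fil}^\bullet$ of $E$ whose non-zero steps are subobjects, together with a splitting on $H^0(E(m_0))$. The framing extends to the Rees module $\sum t^{-i}\mathrm{Fil}^i$ if and only if it kills $\mathrm{Fil}^1$. For a stable framing this forces $\mathrm{Fil}^1=0$, so the sum of the weights is negative unless the subgroup is trivial. If instead a subobject $E'$ is killed, the filtration $\mathrm{Fil}^0=E$, $\mathrm{Fil}^1=E'$, $\mathrm{Fil}^2=0$ has a limit and a positive sum of weights.

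Hence, for one of the characters $\det^{\pm1}$, the stable and the semistable loci both consist of the stable framings. The stabilizer schemes there are trivial, so the quotient map is a $G$-torsor and the quotient $\fN_0$ is a fine moduli scheme. The centre of $G$ acts trivially on $Q_0$ and scales the framing. So the invariant functions on $Q_1$ come from $M_0$, and $\fN_0$ is projective over $M_0$. The nilpotent locus of $M_0$ is projective by Section~\ref{sec:prel}.
\end{proof}

We keep only the connected components of $\fN_0$ on which $\chi((F^{n*}E)(m))=r\chi(\cO_X(m))$ for all $n,m$. Let $\fN_{\red}$ be the reduced nilpotent locus. For a $W$-algebra $R$ in which $p$ is nilpotent, let $\fN(R)$ be the set of isomorphism classes of framed flat $R$-crystals whose reduction modulo $p$ lies in $\fN_0(R/p)$.

\begin{prop}\label{prop:formal}
The functor $\fN$ is a noetherian formal scheme, formally of finite type over $W$. Its reduction modulo $p$ is the completion of $\fN_0$ along $\fN_{\red}$.
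\end{prop}

\begin{proof}
This is Schlessinger's argument, carried out over a base. Flat modules can be patched and our objects have no automorphisms. Hence
\begin{equation}\label{eq:RS}
\fN(R_1\times_RR_2)=\fN(R_1)\times_{\fN(R)}\fN(R_2)
\end{equation}
whenever $R_1\to R$ is surjective with nilpotent kernel. Moreover $\fN$ is a Zariski sheaf and commutes with filtered colimits. On $\F_q$-algebras it is the stated completion, because crystals over such algebras are the connections with nilpotent $p$-curvature.

Let $\Spec B\subset\fN_{\red}$ be an affine open subscheme. Consider pairs $(R,J)$ with $p\in J$ and $J^j=0$, and attach to such a pair the set of $\xi\in\fN(R)$ whose reduction modulo $J$ factors through $\Spec B$. We show by induction on $j$ that this functor is represented by a pair $(B_j,J_j)$, with $B_j$ of finite type over $W$ and $B_j/J_j=B$. Take $B_1=B$. Suppose that $B_j$ and its universal element $\xi_j$ are given.

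For a $B$-module $P$, let $\Phi(P)$ be the set of isomorphism classes of pairs $(R',\xi')$, where $R'$ is a square-zero extension of the $W$-algebra $B_j$ by $P$ and $\xi'$ lifts $\xi_j$. By \eqref{eq:RS}, $\Phi$ is an additive functor. The lifts of $\xi_j$ to the split extension form the module
$$T(P)=\Hom_B(\Omega^1_{\fN_0}\otimes B,P).$$
The universal property of $B_j$ shows that $\mathrm{Der}_W(B_j,P)\to T(P)$ is injective. So the pairs $(R',\xi')$ have no automorphisms, and a trivial pair has a unique trivialization.

The functor $\Phi$ is left exact. Indeed, if $(R',\xi')$ becomes trivial modulo a submodule $P'$, then by \eqref{eq:RS} it comes from the extension $R'\times_{R'/P'}B_j$ by $P'$, and in only one way.

The functor $\Phi$ also commutes with products. Let $(R_a,\xi_a)\in\Phi(P_a)$, and let $R'$ be the fibre product of all the $R_a$ over $B_j$. It is an extension by $P=\prod P_a$. Let $E$ be the universal connection over $B$. The obstruction to lifting the unframed crystal to $R'$ lies in $\Ext^2(E,E\otimes P)$, and the lifts form a torsor under $\Ext^1(E,E\otimes P)$, these groups being taken as crystals. This is the deformation theory of flat modules \cite[IV.3.1]{Ill}, applied on the \v{C}ech nerve of the PD-envelope of a projective embedding of $X$, which is flat over $W$. Since \eqref{eq:perfect} is perfect, both groups commute with products in $P$. So there is a crystal over $R'$ inducing the given crystals over the $R_a$, and their framings assemble to a framing of it. This proves that $\Phi(P)\to\prod\Phi(P_a)$ is surjective. For an element of the kernel the trivializations assemble to a splitting of $R'$, and the element is zero because $T$ commutes with products.

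By Watts' theorem \cite{Wat}, $\Phi=\Hom_B(P_j,-)$ for some module $P_j$. It is finitely generated, since $\Phi$ commutes with filtered colimits. Let $(B_{j+1},\xi_{j+1})$ be the universal element. Given $(R,J,\xi)$ with $J^{j+1}=0$, we obtain a map $B_j\to R/J^j$, and then an element $B_j\times_{R/J^j}R$ of $\Phi(J^j)$. Thus $\xi$ is induced by a unique map $B_{j+1}\to R$ of pairs. This completes the induction.

The universal properties give $B_j=B_{j+1}/J_{j+1}^j$. So $\varprojlim B_j$ is noetherian and formally of finite type, and its formal spectrum represents the open subfunctor of $\fN$ over $\Spec B$.
\end{proof}

Let $N$ be the generic fibre of $\fN$, with its reduced structure. Since $\fN_{\red}$ is proper, the valuative criterion shows that $N$ is separated and without boundary. A point $y\in N(K')$ gives a numerically trivial isocrystal $\cE_y$.

Conversely, {\it every semisimple numerically trivial isocrystal of rank $r$ over $K'$ is some $\cE_y$.} Indeed, it has a lattice with semistable reduction by Lemmas~\ref{lem:langton} and \ref{lem:num}. We take for $\alpha_x$ an isomorphism at the points of $\Sigma$ where the lattice is locally free, and $0$ at the others. This framing is stable by the choice of $\Sigma$.

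\medskip

On the generic fibre the universal crystal is locally free, being flat over $N$ with locally free fibres. Its restrictions to the curves algebraize over affinoids of $N$, and define a morphism
$$\pi:N\lra M,\qquad y\mapsto[\cE_y].$$
Its Frobenius pullback defines a second morphism. This one agrees with $V\circ\pi$ on classical points, and hence everywhere. So $V[\cE]=[F^*\cE]$ for numerically trivial $\cE$ over any coefficient field.

\begin{prop}\label{prop:proper}
If the family of curves is large enough, $\pi$ is proper. If $X$ is a curve of genus $\ge2$, the family consisting of the identity suffices.
\end{prop}

\begin{proof}
Let $y_0$ be a closed point of $\fN_{\red}$. Consider the tangent vectors $v$ at the points $x\in X(k)$ where the connection $E_{y_0}$ is locally free. The coefficients of the characteristic polynomial of the $p$-curvature of $v$ on $E_x$ are functions on $\fN_0$ near $y_0$. As $(x,v)$ varies, they cut out $\fN_{\red}$ set-theoretically in the local scheme at $y_0$. By noetherianity we find a finite affine covering of $\fN$ and, on each member, finitely many of these functions whose lifts generate, together with $p$, an ideal of definition. For each pair $(x,v)$ which occurs, include in the family a curve passing through $x$ with tangent vector $v$.

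On a compact subset $S\subset M$ the $|H_j|$ are bounded away from $1$. Let $y$ be a classical point with $\pi(y)\in S$. By Lemma~\ref{lem:hitchin}, the values $h_j$ for the restrictions of $\cE_y$ to the curves are bounded away from $1$ in absolute value, uniformly in $y$. The same then holds for the values at $y$ of the chosen functions, since modulo $p$ they are linear combinations of the $h_j$. So $y$ lies in a fixed finite union of affinoids of $N$. Classical points being dense, $\pi$ is topologically proper. As $N$ is separated and without boundary, $\pi$ is proper.
\end{proof}

From now on the family of curves is assumed to satisfy Proposition~\ref{prop:proper} for all ranks $\le r$.

\begin{prop}\label{prop:fibre}
Let $z$ be a classical point of $M$. There is an isocrystal $\cG$ with coefficients in $K$ such that:
\begin{itemize}
\itemsep0em
\item[(1)] $\cG$ embeds in a finite sum of isocrystals $\cE_y$, with $y$ classical and $\pi(y)=z$;
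\item[(2)] for every $K'$ and every $y\in N(K')$ over $z$, the isocrystal $\cE_y$ is a quotient of $(\cG\otimes K')^r$.
\end{itemize}
\end{prop}

\begin{proof}
Let $B$ be the reduced fibre $\pi^{-1}(z)$, a proper analytic space. Let $\cE$ be the universal family over $B$, and $\cE_x$ its fibre at a rational point $x$ of $X$. On the generic fibre of each affine local lift of $X$, let $\cG$ be the direct image of $\cE\otimes\cE_x^\vee$ along $B$. This sheaf and the higher direct images are coherent \cite{Kie} and carry connections. So they are locally free, and the fibre of $\cG$ at $x$ is $H^0(B,\mathcal End(\cE_x))$.

Evaluation at a point $y$ of $B$ gives a horizontal map from $\cG$ to $\cE_y\otimes\cE_{y,x}^\vee$, compatible with the gluing between local lifts. Since $B$ is reduced, the kernels of these maps for classical $y$ have zero intersection. By finiteness of the rank, finitely many $y$ suffice. So $\cG$ is a subisocrystal as in (1). The map $\cG\otimes\cE_{y,x}\to\cE_y$ is surjective at $x$, because the fibre of $\cG$ contains the identity. Hence it is surjective, which is (2).
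\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
Put $M_X=\pi(N)$. It is a closed analytic subspace, as $\pi$ is proper. The point $[\cE]$ depends only on the semisimplification of $\cE$. So $M_X$ contains all the points in the statement, and it is $V$-stable. Proposition~\ref{prop:fibre} gives the finiteness. If $[\cE]$ is periodic, the absolutely irreducible constituents of all the $F^{n*}\cE$ therefore form a finite set. The functor $F^*$ preserves irreducibility and is injective on isomorphism classes, so it permutes this set. The converse is clear.
\end{proof}

\section{Proof of Theorem \ref{thm:closing}}\label{sec:closing}

All Banach spaces below are over $K$, with norms taking values in $|K|$. We use the following facts from \cite{Ser}. Such spaces have orthonormal bases, and their closed subspaces have closed complements. Compact operators have a trace, and $\Tr(uv)=\Tr(vu)$ when $u$ is compact and $v$ is bounded.

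\medskip

We first show that $V$ is polarized, up to line bundles which are trivial modulo $p$.

\begin{prop}\label{prop:polar}
After replacing $L$ by a power, each $L_n:=V^{n*}L$ extends from $U$ to a line bundle on $\fU$ which is isomorphic to $L^{q^n}$ modulo $p$.
\end{prop}

\begin{proof}
It suffices to treat one curve $C$. Apply Section~\ref{sec:moduli} to $X=C$, so that $\pi:N\to M$ is proper and surjective. Put $\Lambda_n=(L_n\otimes L^{-q^n})^p$. If $E$ is the universal crystal, then $\pi^*\Lambda_n$ extends to $\fN$ as the $p$-th power of a power of $\Theta(F^{n*}E)\otimes\Theta(E)^{-q^n}$. By \eqref{eq:theta} this extension is trivial modulo $p^2$.

Let $\cU$ be the affinoid covering of $U$ given by a finite affine covering of $\fU$. Let $\cU'$ be a finite affinoid covering of $\pi^{-1}(U)$ which refines both $\pi^{-1}\cU$ and the covering given by an affine covering of $\fN$. Then $\pi^*\Lambda_n$ is defined by a cocycle $\exp(\xi_n)$, with $\xi_n\in Z^1(\cU',\cO)$ of supremum norm at most $|p|^2$.

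We claim that $\xi_n$ has zero image in $R^1\pi_*\cO$. Let $S\subset U$ be an affinoid on which $\Lambda_n$ is trivial. Consider the line bundle $\exp(t\xi_n)$ on the product of $\pi^{-1}(S)$ with the disc $|t|\le1$. Its $H^1$ is a finite $\cO(S)\langle t\rangle$-module, so there is an integer $j$ such that $t-j$ is not a zero divisor on it. At $t=j$ the bundle is $\pi^*\Lambda_n^j$, which is trivial. By the choice of $j$ a generator lifts to a section of the family. Modulo $(t-j)^2$, this section shows that $\xi_n$ is a coboundary on $\pi^{-1}(S)$. The claim follows.

The cocycles with zero image in $R^1\pi_*\cO$ form a closed subspace of $Z^1(\cU',\cO)$. By the Leray sequence and the open mapping theorem, we can write $\xi_n=\pi^*\zeta_n+dc_n$, with $\zeta_n\in Z^1(\cU,\pi_*\cO)$ and $c_n$ bounded independently of $n$. So, for a large integer $b$ independent of $n$, the invertible $\pi_*\cO$-module $\Lambda_n^{p^b}\otimes\pi_*\cO$ is defined by $\exp(p^b\zeta_n)$.

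As $U$ is normal, the quotient of $\pi_*\cO$ by its torsion has a norm and a trace to $\cO_U$. On a connected component of $U$ where this quotient has rank $\delta\ge1$, the bundle $\Lambda_n^{p^b\delta}$ is therefore defined by $\exp(p^b\Tr\,\zeta_n)$. For $b$ large, all these cocycles take values in $1+p\cO_\fU$.
\end{proof}

The next two lemmas are about operators. The {\it joint spectral radius} of a bounded set $\cT$ of operators is $\lim_n\sup\|T_1\cdots T_n\|^{1/n}$, the supremum being taken over $T_i\in\cT$.

\begin{lem}\label{lem:BW}
Let $\cT_0,\cT_1$ be compact $W$-modules of compact operators of norm $\le1$ on a Banach space. Suppose that a product of elements of $\cT_0\cup\cT_1$ has trace zero whenever one factor lies in $\cT_1$. Then for $0\ne a\in W$, the joint spectral radius of $a\cT_0+\cT_1$ is at most $|a|$.
\end{lem}

\begin{proof}
Choose null sequences which topologically generate $a\cT_0$ and $\cT_1$, and let $(T_\nu)$ be their union. Extend scalars to the completion of $K(y_{j\nu})$ for the Gauss norm, the $y_{j\nu}$ being indeterminates. Put
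$$Y_j=\sum_\nu y_{j\nu}T_\nu,\qquad P=Y_1\cdots Y_n,\qquad P'=Y_{n+1}\cdots Y_{2n},\qquad \beta_n(l)=\|\wedge^lP\|.$$
The numbers $\beta_n(l)$ are submultiplicative in $n$. Let $\rho_l=\lim_n\beta_n(l)^{1/n}$. Then $\rho_0=1$, and $\rho_1$ is the joint spectral radius. Also $\rho_l^{1/l}\to0$, because $\rho_l\le\|\wedge^lY_1\|$ and $Y_1$ is compact.

The traces of the powers of $PP'$ do not change when the indeterminates attached to $\cT_1$ are set to zero. By Newton's identities neither does $\Tr\wedge^l(PP')$, so its absolute value is at most $|a|^{2nl}$. For the matrices $A=\wedge^lP$ and $A'=\wedge^lP'$ we have
\begin{multline*}
(AA')_{ij}(A'A)_{uv}-\Tr(AA')A_{iv}A'_{uj}\\
=\sum_{b,c}\big(A_{ib}A_{cv}\,A'_{bj}A'_{uc}-A_{iv}A_{cb}\,A'_{bc}A'_{uj}\big).
\end{multline*}
Here $A_{ib}A_{cv}-A_{iv}A_{cb}$ is a $2\times2$ minor of $A$, and $A'_{bj}A'_{uc}-A'_{bc}A'_{uj}$ is one of $A'$. By the theory of elementary divisors, such minors are bounded by $\beta_n(l-1)\beta_n(l+1)$. By symmetry in the indeterminates, $\|AA'\|=\|A'A\|=\beta_{2n}(l)$. Thus
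$$\beta_{2n}(l)^2\le\beta_n(l)^2\max\big(\beta_n(l-1)\beta_n(l+1),\ |a|^{2nl}\big),$$
and so $\rho_l^2\le\max(\rho_{l-1}\rho_{l+1},|a|^{2l})$. If $\rho_1>|a|$, induction on $l$ gives $\rho_l\ge\rho_1^l$ and $\rho_{l+1}/\rho_l\ge\rho_l/\rho_{l-1}$. This contradicts $\rho_l^{1/l}\to0$.
\end{proof}

The cohomology of a complex of Banach spaces need not be separated. We write $\ol H^i$ for the quotient of the cocycles by the closure of the coboundaries.

Consider a collection of chain maps of norm $\le1$ between bounded complexes whose differentials have norm $\le1$. We say that it has {\it rate} $\epsilon<1$ if there is a constant $R$ with the following property. For every composite $S$ of $n$ of these maps and every cochain $c$, one can write
\begin{equation}\label{eq:rate}
Sc=db+e,\qquad\|b\|\le R\|c\|,\qquad\|e\|\le R\max(\epsilon^n\|c\|,\|dc\|).
\end{equation}

\begin{lem}\label{lem:rate}
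\begin{itemize}
\itemsep0em
\item[(1)] Let $\cT$ be a compact set of compact endomorphisms of one complex, of norm $\le1$. If its joint spectral radius on every $\ol H^i$ is less than $\epsilon$, then $\cT$ has rate $\epsilon$. So does the collection of all finite matrices with entries in $\cT$.
\item[(2)] Suppose that each complex has a given subcomplex, termwise an orthogonal summand, and that the maps respect these. If the induced collections on the subcomplexes and on the quotients have rate $\epsilon$, then the collection has rate $\epsilon^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Choose $l$ such that products of $l$ elements of $\cT$ have norm less than $\delta:=\epsilon^{l+2}$ on all $\ol H^i$. Let $\Xi$ be the closure of the union of the images of the unit ball under $\cT$. It is compact, since $K$ is locally compact. So there is an $R\ge1$ such that
\begin{itemize}
\itemsep0em
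\item[(a)] any $u\in\Xi$ with $\|du\|\le1/R$ is within $\delta$ of a cocycle;
\item[(b)] any $u\in\Xi$ in the closure of the coboundaries is within $\delta$ of some $db$ with $\|b\|\le R$.
\end{itemize}
Let $S=T'S_0T''$ be a product of length $l+2$, and let $\|c\|=1$. If $\|dc\|>1/R$, take $b=0$. Otherwise apply (a) to $T''c$, then the bound on $S_0$, and then (b) after applying $T'$. In both cases $Sc=db+e$, with
$$\|b\|\le R\|c\|,\quad\|e\|\le\max(\delta\|c\|,R\|dc\|),\quad\|e\|\le\|c\|,\quad\|de\|\le\|dc\|.$$
Applying this repeatedly, with $e$ in place of $c$, gives \eqref{eq:rate} for a larger $R$. The entries of a product of matrices are sums of products, so the last assertion follows from the ultrametric inequality.

(2) Write $S=S_2S_1$, where the factors have lengths $n_1,n_2\ge(n-1)/2$. Apply \eqref{eq:rate} to $S_1$ on the quotient, and lift $b$ and $e$ isometrically. Then $c'=S_1c-db-e$ lies in the subcomplex, and
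$$\|c'\|\le R\|c\|,\qquad\|dc'\|\le R\max(\epsilon^{n_1}\|c\|,\|dc\|).$$
Applying \eqref{eq:rate} to $S_2c'$ finishes the proof.
\end{proof}

Now let $Z\subset U$ be as in Theorem~\ref{thm:closing}, with its reduced structure, and let $\fZ$ be its flat closure in $\fU$. The special fibres of $\fZ$ and $\fZ\times\fZ$ are projective over affine schemes, so Serre's vanishing theorem applies to them. If a $W$-flat coherent sheaf has no higher cohomology modulo $p$, then it has none, and its sections modulo $p$ lift.

Replacing $L$ by a power, we may therefore assume two things. First, $L^b\otimes L_n^{b'}$ has no higher cohomology on $Z$ whenever $b+b'q^n>0$. Secondly, there are sections $x_0,\dots,x_s$ of $L$ which define an immersion of $\fZ$ into formal projective space. Then the sections $x_j\boxtimes x_l-x_l\boxtimes x_j$ generate the ideal of the diagonal of $\fZ$.

\medskip

We compute cohomology by the \v{C}ech complex $C(\cU,-)$, where $\cU$ comes from a finite affine covering of $\fZ$ on each member of which some $x_j$ generates $L$. By \eqref{eq:inner} there are finite families $\cD=(D_a)$ and $\cD'=(D'_a)$ of affinoids in $Z$, with $D_a\Subset D'_a$ and $V(Z)\subset\bigcup D_a$. Given a map $V^*\cG\to\cG'$ of vector bundles, the induced map on cohomology is computed by
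\begin{multline}\label{eq:zigzag}
C(\cU,\cG)\to C(\cU\cap\cD',\cG)\xleftarrow{\sim}C(\cD',\cG)\to C(\cD,\cG)\\
\to C(\cU\cap V^{-1}\cD,\cG')\xleftarrow{\sim}C(\cU,\cG').
\end{multline}
The restriction from $\cD'$ to $\cD$ is compact. The backward arrows are quasi-isomorphisms, so their cones have bounded contractions. We fix such contractions for the powers of $L$, and hence homotopy inverses.

For $\sigma\in H^0(Z,L_1^m\otimes L^{-m})$, the composite \eqref{eq:zigzag} is then a compact endomorphism $T_\sigma$ of $C(\cU,L^{-m})$. It depends linearly and continuously on $\sigma$, and induces $\sigma V^*$ on cohomology. The same diagram shows that $V^{n*}$ is compact on the spaces $\ol H^i$ for $n\ge1$.

\begin{prop}\label{prop:trace}
Let $\nu=s(s+1)/2$, $m>3\nu$ and $n\ge1$. If $\sigma\in H^0(Z,L_n^m\otimes L^{-m})$ vanishes at the fixed points of $V^n$, then $\sigma V^{n*}$ has trace zero on $\ol H^i(Z,L^{-m})$ for every $i$.
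\end{prop}

\begin{proof}
The $\nu$ sections $u_{jl}=x_j\,V^{n*}x_l-x_l\,V^{n*}x_j$ of $L\otimes L_n$, for $j<l$, generate the ideal $J$ of the fixed locus. This locus is finite and reduced by Theorem~\ref{thm:AY}, so $\sigma$ is a section of $J\otimes L_n^m\otimes L^{-m}$.

Twist the Koszul complex of the $u_{jl}$ by $L_n^m\otimes L^{-m}$. Its terms are sums of copies of $L_n^{m-t}\otimes L^{-m-t}$ with $0\le t\le\nu$. They have no higher cohomology, because $(m-t)q^n-m-t\ge m-3\nu>0$. Its homology sheaves have finite support, so they have none either. By descending induction on $t$, the same holds for the sheaves of cycles and of boundaries. Hence
$$\sigma=\sum_{j<l}g_{jl}u_{jl},\qquad g_{jl}\in H^0(Z,L_n^{m-1}\otimes L^{-m-1}).$$
Let $A=g_{jl}V^{n*}$, a compact operator from $\ol H^i(L^{-m+1})$ to $\ol H^i(L^{-m-1})$. Then $g_{jl}u_{jl}V^{n*}=x_jAx_l-x_lAx_j$. Its trace is $\Tr(Ax_lx_j)-\Tr(Ax_jx_l)=0$.
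\end{proof}

For a closed analytic subspace $Z'\subset U$, the power-bounded functions vanishing on $Z'$ form a coherent sheaf on $\fU$. Let $d(z,Z')$ be the maximum of $|f(z)|$ over local generators $f$ of this sheaf. It is a continuous function of $z\in U$ with values in $[0,1]$ and zero set $Z'$.

Replacing $V$ by an iterate does not change the periodic points, and invariant measures stay invariant. So in the proof of Theorem~\ref{thm:closing} we may take $q$ as large as we wish.

\begin{prop}\label{prop:ineq}
For $q$ large, there are constants $\theta>0$ and $C_0$ with the following property. For every non-zero $a\in p^2W$ there is an $R$ such that
$$\prod_{j=0}^{n-1}\max\big(|a|,\,d(V^jz,Z^{\per})\big)\le R\,(C_0|a|^\theta)^n\qquad(z\in Z,\ n\ge1).$$
\end{prop}

\begin{proof}
By continuity it suffices to consider $z\in Z(K')$, with $K'$ finite over $K$. All bounds below are independent of $z$ and $K'$. A space obtained by extending scalars to $K'$ is regarded as a sum of copies of the original one, by means of a $W$-basis of $W'$.

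Let $I\subset\cO_Z$ be the radical ideal of $Z^{\per}$. Fix $m>3\nu$ so large that $L_1^m\otimes L^{-m}$ and $I\otimes L_1^m\otimes L^{-m}$ are generated by finite sets $\mathcal S_0$ and $\mathcal S_1$ of global sections.

\medskip

{\it Step 1: a complex for each point.} Choose $i$ with $|x_i(z)|$ maximal, and put $\ell^z_j=x_j-(x_j/x_i)(z)\,x_i$ for $j\ne i$. Let $\cK_z$ be the Koszul complex of these $s$ sections, twisted by $L^{-m}$. Its term of degree $-t$ is a sum of copies of $L^{-m-t}$. Let $C_z$ be the total complex of $C(\cU,\cK_z)$, with the norm given by $\fZ$. It is filtered by the Koszul degree, in $s+1$ steps.

Evaluation at $z$, in the basis $x_i^{-m}$, gives a uniformly bounded chain map $\mathrm{ev}_z:C_z\to K'$. There is a $0$-cocycle $c_z$ with $\|c_z\|\le1$ and $\mathrm{ev}_z(c_z)=1$. Indeed, on $\mathbb P^s_{W'}$ the same Koszul complex resolves a $W'$-point, so such a cocycle exists there for the standard covering, and we pull it back.

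\medskip

{\it Step 2: a chain map for each point.} Apply Serre vanishing on $\fZ\times\fZ$ to the sheaf of relations among the $x_b\boxtimes x_c-x_c\boxtimes x_b$, twisted by $L_1\boxtimes L_1$. For $q$ large it gives
$$V^*x_j\boxtimes V^*x_l-V^*x_l\boxtimes V^*x_j=\sum_{b,c}g^{bc}_{jl}\,(x_b\boxtimes x_c-x_c\boxtimes x_b),$$
where the $g^{bc}_{jl}$ lie in $H\widehat\otimes H$ and $H=H^0(Z,L_1\otimes L^{-1})$. Evaluate the second variable at $z$. The norm on $L_1$ given by its extension to $\fZ$ and the norm pulled back from $L$ have bounded ratio, since $Z$ is compact. So we obtain
$$V^*\ell^{Vz}_j=\sum_l\gamma_{jl}\,\ell^z_l,\qquad\gamma_{jl}\in W'\otimes B_1,$$
for a fixed compact $W$-submodule $B_1\subset H$. The $t\times t$ minors of the matrix $\gamma$ lie in $W'\otimes B_t$, where $B_t$ is the compact module topologically generated by the products of $t$ elements of $B_1$.

For $\sigma\in a\mathcal S_0\cup\mathcal S_1$, the maps $\sigma\cdot\wedge^t\gamma$ form a chain map $V^*\cK_{Vz}\to\cK_z$. We choose $\sigma$ with $|\sigma(z)|$ maximal. Then \eqref{eq:zigzag} yields a chain map
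$$T_z:C_{Vz}\lra C_z.$$
To invert the backward arrows on total complexes we proceed as follows. Let $h$ be the fixed termwise contraction of a cone, and $\partial$ the Koszul differential. Then $h(1+\partial h+h\partial)^{-1}$ is a contraction of the total cone, the inverse being a finite geometric series. It is uniformly bounded, it respects the filtration, and it induces $h$ on the graded pieces.

For $u=0,1$, let $\cT_u^t$ be the compact $W$-module generated by the endomorphisms $T_{\sigma b}$ of $C(\cU,L^{-m-t})$, with $\sigma\in\mathcal S_u$ and $b\in B_t$. The map $T_z$ respects the filtrations, and its graded piece of index $t$ is a matrix with entries in $a\cT^t_0+\cT^t_1$. After multiplying $\mathcal S_0$ and $\mathcal S_1$ by a fixed power of $p$, all $T_z$ and all elements of the $\cT^t_u$ have norm $\le1$.

On $H^0$ we have $\mathrm{ev}_z\circ T_z=\sigma(z)\,\mathrm{ev}_{Vz}$, with $\sigma(z)$ read in the chosen bases. Moreover
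\begin{equation}\label{eq:sigma}
|\sigma(z)|\ge C_1^{-1}\max\big(|a|,d(z,Z^{\per})\big),
\end{equation}
where $C_1$ does not depend on $a$.

\medskip

{\it Step 3: the estimate.} A product $T_{\tau_0}\cdots T_{\tau_{n-1}}$ acts on cohomology as $\tau V^{n*}$, with $\tau=\prod_jV^{j*}\tau_j$. If one of the $\tau_j$ vanishes at all periodic points, so does $\tau$. Proposition~\ref{prop:trace} therefore shows that $\cT^t_0$ and $\cT^t_1$ satisfy the hypothesis of Lemma~\ref{lem:BW} on each $\ol H^i(Z,L^{-m-t})$. So $a\cT^t_0+\cT^t_1$ has joint spectral radius at most $|a|$ there. By Lemma~\ref{lem:rate}, the collection of all $T_z$ has rate $(2|a|)^\theta$, with $\theta=2^{-s}$.

It follows that $T_zT_{Vz}\cdots T_{V^{n-1}z}(c_{V^nz})$ differs from a coboundary by a cochain of norm at most $R(2|a|)^{\theta n}$. Apply $\mathrm{ev}_z$ and use \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
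Let $\mu$ be an invariant probability measure. Take logarithms in Proposition~\ref{prop:ineq}, integrate, divide by $n$ and let $n\to\infty$. This gives
$$\int\log\max\big(|a|,d(z,Z^{\per})\big)\,d\mu(z)\le\log C_0+\theta\log|a|.$$
Divide by $\log|a|$ and let $a\to0$. Dominated convergence yields $\mu(Z^{\per})\ge\theta$.

The sets $Z^{\per}\subset V^{-1}(Z^{\per})$ have the same measure, so the restriction of $\mu$ to $Z\setminus Z^{\per}$ is invariant too. If it were non-zero, its normalization would violate the inequality just proved. The last assertion follows because a continuous self-map of a non-empty compact space has an invariant probability measure.
\end{proof}

\section{Proofs of Theorems \ref{thm:HL}, \ref{intro2} and \ref{intro1}}\label{sec:appl}

To apply Theorem~\ref{thm:closing} to the divisions of an isocrystal, we must keep them away from $Z^{\per}$. Let $\Omega\subset\Nil$ be the open subset of classes of connections whose pullback by $F$ is semistable. Then $F^*$ induces a continuous map $\Omega\to\Nil$.

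\begin{lem}\label{lem:lyap}
Let $Z'\subset U$ be a $V$-stable closed analytic subspace. If $z\in U$ reduces to a point $w$ of $\Omega$, then $Vz$ reduces to $F^*w$ and $d(Vz,Z')\le d(z,Z')$.
\end{lem}

\begin{proof}
Choose affine open subsets $w\in\Omega_1\subset\Omega$ and $\Omega_2\subset\Nil$ with $F^*\Omega_1\subset\Omega_2$. Let $U_1,U_2\subset U$ be their inverse images, which are generic fibres of affine open subsets of $\fU$. If a classical point of $U_1$ is represented by a lattice $E$ with semistable reduction, then its image is represented by $F^*E$, which has semistable reduction as well. Hence $V(U_1)\subset U_2$. Since $\Omega_2$ can be an arbitrarily small neighbourhood of $F^*w$, the first assertion follows. A power-bounded function on $U_2$ which vanishes on $Z'$ pulls back to such a function on $U_1$. This gives the inequality.
\end{proof}

\begin{prop}\label{prop:special}
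Let $\cE$ be a convergent isocrystal of rank $r$ on $X$ with coefficients in $K'$. Put $z_n=[\cE^{(n)}]$, and let $Z$ be the Zariski closure of $\{z_n\}_{n\in\Z}$ in $U$. Assume that $z_n$ reduces into $\Omega$ for $n\gg0$. Then
\begin{itemize}
\itemsep0em
\item[(1)] $Z=Z^{\per}$;
\item[(2)] if $\cE$ is absolutely irreducible, there is an absolutely irreducible periodic isocrystal $\cA$ of rank $r$ with $[\cA]\in Z$, whose Betti numbers and whose ranks of the Lefschetz maps $\eta^i$ are those of $\cE$.
\end{itemize}
\end{prop}

\begin{proof}
(1) We have $Vz_{n+1}=z_n$. Suppose that $z_{n_0}\notin Z^{\per}$ for some $n_0$. As $Z^{\per}$ is $V$-stable, we may take $n_0$ large. Lemma~\ref{lem:lyap} then gives $d(z_n,Z^{\per})\ge d(z_{n_0},Z^{\per})>0$ for $n\ge n_0$. The accumulation points of $z_n$ for $n\to+\infty$ form a non-empty compact $V$-stable set disjoint from $Z^{\per}$. This contradicts Theorem~\ref{thm:closing}.

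(2) We first check that the points $y$ for which $\cE_y$ is not absolutely irreducible form a closed analytic subset of $N$. We indicate ranks by superscripts. For $0<r'<r$, the direct sum map $M^{r'}\times M^{r-r'}\to M^r$ is finite, as one sees over $\mathbb C$ on the character varieties. So the space of triples
$$(y',z'',y)\in N^{r'}\times M^{r-r'}\times N^r\qquad\text{with}\qquad\pi(y')\oplus z''=\pi(y)$$
is proper over $N^r$. In it, the condition $\Hom(\cE_{y'},\cE_y)\ne0$ is Zariski closed, because \eqref{eq:perfect} is perfect. By Lemma~\ref{lem:num}, every irreducible subobject of $\cE_y$ is some $\cE_{y'}$. Hence the union of the images of these closed subsets is the reducible locus.

Choose points $y_n\in N(K')$ representing $\cE^{(n)}$. Let $T$ be their Zariski closure in the compact space $\pi^{-1}(U)$. Then $\pi(T)=Z$. Choose an irreducible component $T_1$ of $T$ which maps onto an irreducible component $Z_1$ of $Z$. The $\cE^{(n)}$ are absolutely irreducible. They all have the same Betti numbers and Lefschetz ranks, since $F^*$ is bijective on cohomology and $F^*\eta=q\eta$. By the previous paragraph and the perfectness of \eqref{eq:perfect}, the same properties hold on $T_1$ outside a nowhere dense closed analytic subset $T_2$.

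Over a non-empty Zariski open subset of $Z_1$, the fibres of $T_2$ have dimension less than $\dim T_1-\dim Z_1$. Every fibre of $T_1$ has at least this dimension. By (1), this open subset contains a periodic point. Take a classical point $y\in T_1\setminus T_2$ over it. Then $\cA=\cE_y$ is periodic by Theorem~\ref{thm:moduli}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
Asymptotic semistability implies that $[\cE^{(n)}]$ reduces into $\Omega$ for $n\gg0$, so (1) is Proposition~\ref{prop:special}~(1). If $\cE$ is semisimple, it is a sum of absolutely irreducible objects over a finite extension of $\breve K$. The condition on the reduction passes to direct summands. Each summand satisfies hard Lefschetz by Proposition~\ref{prop:special}~(2) and Lemma~\ref{lem:comp}~(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
We check that the isocrystals in question are asymptotically semistable. A torsion free infinitesimal crystal is infinitely divisible by Frobenius as a crystal \cite[Thm.~2.1]{BerD}. On a curve, the reductions of its divisions are bundles $E_n$ such that $E_n$ is the pullback of $E_{n+1}$ by absolute Frobenius. They have degree $0$, and $\mu_{\max}(E_n)\le p^{-n}\mu_{\max}(E_0)$. So $E_n$ is semistable for $n\gg0$, which is what is required.

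In the other two cases, every division has a lattice whose reduction is strongly $\mu$-semistable with vanishing Chern classes \cite[Props.~3.1, 4.1, 4.2]{ES}. Such a sheaf is a numerically flat vector bundle \cite[\S\S4, 5]{Lan11}. Its pullback to any curve is therefore strongly semistable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
If $f^*$ makes all convergent isocrystals unipotent, apply this to the direct image of $\cO$ under a finite \'etale covering of $X$. Its pullback is unipotent and semisimple, hence constant, so the covering splits over $Y$. Thus $\Gamma$ is trivial.

Conversely, suppose that $\Gamma$ is trivial (resp.\ abelian), and let $\cE$ be convergent of rank $r$. We may assume that $\dim Y>0$ and that $f$ is defined over $\F_q$. Choose a family of curves in $Y$ as in Proposition~\ref{prop:proper}, for all ranks $\le r$, and include in it a curve $C$ with $\pi_1(C)\to\pi_1(Y)$ surjective. Denote the associated spaces by $U_Y$ and $\Omega_Y$. Complete this family to a sufficiently large family for $X$. Then there is a projection $\mathrm{pr}:U\to U_Y$ commuting with $V$.

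Let $Z'\subset U_Y$ be the point given by the constant connection (resp.\ the closed subspace of direct sums of connections of rank $1$). It is $V$-stable. Put $Z=M_X\cap U$. By Theorem~\ref{thm:moduli} and Lemma~\ref{lem:comp}~(1), we have $\mathrm{pr}(Z^{\per})\subset Z'$.

Put $z_n=[\cE^{(n)}]$ and $w_n=\mathrm{pr}(z_n)$. We claim that
\begin{equation}\label{eq:away}
d(w_n,Z')\ge d(w_0,Z')\qquad(n\ge0).
\end{equation}
The space $Z'$ reduces into the closed set $\Omega_0$ consisting of the constant class (resp.\ of the sums of rank $1$ connections of degree $0$). This set lies in $\Omega_Y$ and is stable under $F^*$. If $w_n$ does not reduce into $\Omega_0$, then $d(w_n,Z')=1$. If it does, then so do $w_{n-1},\dots,w_0$, and \eqref{eq:away} follows from Lemma~\ref{lem:lyap}.

By Theorem~\ref{thm:closing}, some accumulation point of $(z_n)_{n\ge0}$ lies in $Z^{\per}$. Hence $\inf_nd(w_n,Z')=0$, and \eqref{eq:away} gives $w_0\in Z'$. The same argument applied to $\cE^{(n)}$ gives $w_n\in Z'$ for all $n$. It remains to pass from the curves to $Y$.

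Suppose that $\Gamma$ is trivial. Apply Proposition~\ref{prop:fibre} on $Y$ to the point $Z'$, which is fixed by $V$. For a classical point $y$ over it, the constituents of $\cE_y$ are periodic and become unipotent on $C$. They are constant by Lemma~\ref{lem:comp}~(2). So the isocrystal $\cG$ of that proposition is unipotent. The semisimplification of $f^*\cE$ is a quotient of $(\cG\otimes\breve K)^r$, which proves (1).

Suppose that $\Gamma$ is abelian, and let $\cE'$ be an absolutely irreducible constituent of $f^*\cE$. On the chosen curves, the constituents of all the ${\cE'}^{(n)}$ have rank $1$. So Proposition~\ref{prop:special} applies to $\cE'$. It gives an absolutely irreducible periodic isocrystal on $Y$, of the same rank as $\cE'$, whose constituents on $C$ have rank $1$. By Lemma~\ref{lem:comp}~(2) this rank is $1$, which proves (2).
\end{proof}

\end{document}
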